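# Presentations of contracting branch groups: short proofs and a finitely presented example

Claude

*Autonomous unpublished manuscript*

**Abstract.** A theorem of Bartholdi asserts that a finitely generated, contracting, self-similar, regular branch group is finitely $L$-presented, is not finitely presented, and has a Schur multiplier of a restricted form. We give short proofs of the first and third assertions in full generality. The second assertion is false as stated: we construct a finitely presented group satisfying all the hypotheses. We also give a short proof of that assertion under the stronger form of contraction that the original argument uses.

## 1. Introduction

Grigorchuk showed that his group is not finitely presented [7] and computed its Schur multiplier [8]. Lysionok presented it by iterating a substitution on finitely many relators [10], and Sidki found a recursive presentation of the Gupta–Sidki group [14]. The general statement is the main theorem of Bartholdi [1].

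> Let $G$ be a finitely generated, contracting, semi-fractal, regular branch group. Then:
>
> (a) $G$ is finitely $L$-presented;
>
> (b) $G$ is not finitely presented;
>
> (c) $H_2(G,\mathbb Z)\cong B_0\oplus B^{\infty}$ for abelian groups $B_0,B$ of finite rank.

Here $B^\infty$ is a countable direct sum. The theorem is surveyed in [2], and (a) and (b) are restated in [3]. I know of no general proof other than that of [1]. Benli, Grigorchuk and de la Harpe [4] prove stronger forms of (b) when a contracting cover of $G$ contains a non-abelian free group.

The theorem cannot be proved as stated, because (b) is false. We prove the following.

**Theorem A.** *Let $G$ satisfy the hypotheses above.*

1. *$G$ is finitely $L$-presented.*
2. *$H_2(G,\mathbb Z)\cong B_0\oplus B^\infty$, with $B_0$ of finite rank and $B$ finitely generated.*
3. *If the contraction inequality holds for lengths in the free group on the generators, then $G$ is not finitely presented.*

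**Theorem B.** *There is a finitely presented, contracting, semi-fractal, regular branch group. It satisfies $G=G\wr_X A$, where $A=\mathrm{GL}_{1024}(\mathbb F_2)$ and $X=\mathbb F_2^{1024}\setminus\{0\}$.*

**What is new.** The proof of (a) in [1] builds two successive finitely presented covers, lifts the self-similarity to them, presents the image of the lift, and analyses a chain of kernels. We keep its substitutions but need none of these steps. We write down three families of relators in a free group and make one induction on length.

For (c), the argument outlined in [1] arrives at an isomorphism $H_2(K)\cong H_2(K)\oplus B$, which does not determine $H_2(K)$. We reduce (c) to a finitely generated $\mathbb Z[t]$-module. Section 7 shows that $B_0$ cannot always be taken finitely generated, so "finite rank" must have its usual meaning for abelian groups.

The proof of (b) in [1, §3.1] applies the contraction inequality, which concerns lengths in $G$, to relators regarded as words. Shortening those words uses relations of $G$, and these are missing from the presentation obtained. Theorem A(3) proves (b) when contraction is read at the level of words. Theorem B shows that (b) fails for the word metric of $G$. To my knowledge no finitely presented branch group was known; see [2, §0.3].

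**Standard facts used.** From [5] we use Hopf's formula, the five-term exact sequence, the Künneth formula, and transfer with its double coset formula. We also use the following.

* **(F1)** If $\Delta$ is a perfect normal subgroup of $\Pi$ and $H_2(\Pi/\Delta)=0$, then $H_2(\Delta)\to H_2(\Pi)$ is onto. This is immediate from the Hochschild–Serre spectral sequence [5].
* **(F2)** If the torsion subgroup of an abelian group has finite exponent, then it is a direct summand and a direct sum of cyclic groups [9].
* **(F3)** For $n\ge5$, the group $\mathrm{GL}_n(\mathbb F_2)$ is simple and has $H_2=0$ [15].

## 2. Definitions

A *finite $L$-presentation* consists of a finitely generated free group, finite subsets $Q,R$ of it, and a finite set $\Phi$ of endomorphisms. Its relators are $Q\cup\Phi^*(R)$, where $\Phi^*$ is the monoid generated by $\Phi$.

Let $X$ be a finite alphabet with $|X|\ge2$. Automorphisms of the tree $X^*$ act on the right. The *section* $g|_v$ is defined by $(vw)g=(vg)(w\,g|_v)$. The automorphism $v*k$ acts as $k$ below $v$ and trivially elsewhere. We use the same notation for coordinates in any wreath product. With $k^g=g^{-1}kg$,

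$$(gh)|_v=g|_v\,h|_{vg},\qquad (v*k)^g=(vg)*k^{g|_v}.\tag{1}$$

Let $G\le\operatorname{Aut}(X^*)$ have a finite generating set $S$, with word length $\|\cdot\|$. The hypotheses, as used in [1], are these.

* $G$ is *semi-fractal*, or self-similar: taking sections embeds $G$ in $G\wr\operatorname{Sym}(X)$.
* $G$ is *regular branch*: it is transitive on each level and has a finite-index subgroup $K$ with $x*K\le K$ for all $x\in X$. By (1), the normal core of $K$ has the same property, so we take $K$ normal.
* $G$ is *contracting*: there is $D$ such that $\|g|_x\|<\|g\|$ for all $x\in X$ whenever $g$ fixes the first level and $\|g\|>D$.

**Lemma 1.** *There are $n,L\ge1$ such that, for every word of length $L$, all level-$n$ sections of the element it represents have length less than $L$.*

*Proof.* Take $n=1$, and let $H$ be the stabiliser of the first level. Using a finite transversal of $H$, we find an integer $C\ge 0$ with $\|g|_x\|\le\|g\|+C$ for all $g$ and $x$. Thus a word of length $\ell>D+C$ representing an element of $H$ has sections of length less than $\ell$.

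Apply the pigeonhole principle to the $H$-cosets of prefixes. For large $L$, every word of length $L$ factors as $uh_1\cdots h_{2C+1}u'$, where each $h_j$ is a word of the kind just described. Its sections have length at most $L+2C-(2C+1)$. ∎

Another common definition of contraction asks that all sufficiently deep sections of each element lie in one finite set [11]. This gives Lemma 1 at once, so A(1) and A(2) hold for that definition too. Conversely, the conclusion of Lemma 1 gives the definition above over the alphabet $X^n$.

## 3. The $L$-presentation

*Proof of Theorem A(1).* Write $G=F/N$ with $F$ free on $S$. Lift the sections to a homomorphism $F\to F\wr\operatorname{Sym}(X)$. Sections of elements of $N$ lie in $N$.

Let $E\ge E_1$ be the preimages in $F$ of $K\ge K^X$. Both have finite index, so they are free of finite rank. Let $T$ be a basis of $E$. Lift each map $k\mapsto x*k$ to an endomorphism $\phi_x$ of $E$, and put $\Phi=\{\phi_x:x\in X\}$. Each $\phi_x$ preserves $N$.

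Take $n,L$ from Lemma 1. Let the integer $C_1$ bound the lengths in $F$ of the level-$n$ sections of words of length at most $L$, and put $\ell=(C_1+1)L$. Let $R\subset N$ be the finite set consisting of:

* (i) $[\phi_x(t),\phi_y(t')]$, for $x\ne y$ and $t,t'\in T$;
* (ii) $w^{-1}\prod_x\phi_x(w|_x)$, for $w$ in a finite generating set of $E_1$;
* (iii) the elements of $N$ of length at most $\ell$, and their conjugates by a transversal of $E$ in $F$.

Let $M\le N$ be the normal closure of $\Phi^*(R)$ in $E$. It is $\Phi$-invariant. By (iii), it contains the normal closure $N_0$ in $F$ of the relators of length at most $\ell$. We show that $M=N$.

By (i), the map $w\mapsto\prod_x\phi_x(w|_x)$ is a homomorphism $E_1\to E/M$. By (ii), it is the natural map. So an element of $N$ lies in $M$ if all its first-level sections do. By iteration, the same holds for level $n$.

Now induct on the length of $w\in N$. We may assume that the length exceeds $\ell$. Cut $w$ into $k>C_1$ pieces of length $L$ and a shorter remainder. A level-$n$ section of $w$ is a product of sections of the pieces. Since $C_1+L\le\ell$, Lemma 1 lets us replace the section of each full piece, modulo $N_0$, by a word of length less than $L$. The result is an element of $N$ of length at most $k(L-1)+C_1<kL$, which lies in $M$ by induction. Hence $w\in M$.

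Thus $G$ has a finite $L$-presentation on $S\sqcup T$. The set $Q$ expresses each $t\in T$ as a word in $S$, the set $R$ is written in the basis $T$, and each $\phi_x$ is extended by the identity on $S$. ∎

## 4. The Schur multiplier

*Proof of Theorem A(2).* By Section 3, the abelian group $\bar N=N/[N,E]$ is generated by $\Phi^*(R)$. By Hopf's formula, $H:=H_2(K)$ is the kernel of $\bar N\to E^{\rm ab}$. For $v=x_1\cdots x_j$, the map $\phi_v=\phi_{x_1}\cdots\phi_{x_j}$ acts on $H$ as the map induced by $k\mapsto v*k$.

Choose a finitely generated subgroup $U\le\bar N$ containing the image of $R$, with $U+H=\bar N$. The group $G$ acts on $H$ through the finite group $G/K$. So there is a finitely generated $G$-invariant subgroup $V\le H$ containing $H\cap(U+\sum_x\phi_xU)$. Then $\phi_xU\subseteq U+V$, whence $\bar N=U+\sum_v\phi_vV$. Intersecting with $H$ gives

$$H=\sum_{v\in X^*}\phi_vV.\tag{2}$$

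Fix $o\in X$. For $J\le G$, put $\partial J=\{g|_o:g\in J,\ og=o\}$. The groups $G\ge\partial G\ge\partial^2G\ge\cdots$ are level-transitive and contain $K$. They therefore stabilise at a level-transitive group $J=\partial J$.

By (1) and $J=\partial J$, the map $\phi_o$ descends to the coinvariants $H_J$. By (1) and level-transitivity, $\phi_vV$ and $\phi_o^{|v|}V$ have the same image in $H_J$. So (2) makes $H_J$ a finitely generated $\mathbb Z[t]$-module, with $t$ acting as $\phi_o$.

Since $\mathbb Z[t]$ is Noetherian, the torsion subgroup of $H_J$ has finite exponent, and its $\mathbb Z[t]$-torsion submodule $Z$ satisfies $\dim_{\mathbb Q}(Z\otimes\mathbb Q)<\infty$. The quotient $H_J/Z$ embeds in a free $\mathbb Z[t]$-module, so it is free abelian.

Transfer and inclusion give maps $H_2(G)\to H_J\to H_2(G)$ whose composite is multiplication by $[G:K]$. Hence the torsion subgroup of $H_2(G)$ has finite exponent. By (F2) it has a complement $Y$, and $Y$ embeds in $H_J$. Thus $Y$ is the direct sum of the finite-rank group $Y\cap Z$ and a free abelian group.

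It follows that $H_2(G)$ is the direct sum of $Y\cap Z$ and countably many cyclic groups of finitely many isomorphism types. Let $B$ be the sum of one group of each type that occurs infinitely often. Put $Y\cap Z$ and the summands of the other types in $B_0$. ∎

## 5. When there is no finite presentation

The chain of kernels below goes back to Grigorchuk [7]; see also [4].

**Proposition 2.** *Let $G$ be as in Section 2, and write $G=\Gamma/N$ with $\Gamma$ finitely generated and virtually free. Suppose that the sections lift to a homomorphism $\Gamma\to\Gamma\wr\operatorname{Sym}(X)$ under which each element of $N$ has only trivial sections on some level. Then $G$ is not finitely presented.*

*Proof.* The group $N$ is the increasing union of the kernels of the maps $\Gamma\to\Gamma\wr\operatorname{Sym}(X^n)$. If $G$ is finitely presented, then $N$ equals one of these kernels. A finite-index subgroup $G_0\le G$ then embeds in a product of $|X|^n$ free groups.

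The group $K$ is infinite, finitely generated and commensurable with $K^X$. Comparing ranks shows that it is not virtually abelian. So the groups $G_0\cap(v*K)$, for $v\in X^{n+1}$, are non-abelian and commute with each other. Two of them have non-abelian image in the same free factor, which is impossible. ∎

*Proof of Theorem A(3).* Take $\Gamma=F$. By contraction in $F$, there is $D'$ such that all sufficiently deep sections of any $w\in N$ have length at most $D'$ in $F$.

Suppose that $w$ has non-trivial sections on every level. Along a long enough path one of them repeats, so $s|_v=s$ for some $1\ne s\in N$ and some non-empty $v$. Then $s^k|_v=s^k$ for all $k$. All powers of $s$ therefore have length at most $D'$, which is absurd. So Proposition 2 applies. ∎

## 6. A finitely presented example

We construct a finite presentation in which every relator is a section of a relator. Such a presentation can imply its own copies on all levels of the tree. The construction stays finite because a single formula, (4) below, handles all the auxiliary generators.

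Generators that recur among their own sections were used by P. M. Neumann [13] to obtain groups $G\cong G\wr A$. Isolating a coordinate by a commutator goes back to [12]. The self-referential design was suggested by the fixed-point tilings of [6].

### 6.1. Construction

Let $A=\mathrm{GL}_{1024}(\mathbb F_2)$. It acts 2-transitively on the set $X$ of non-zero vectors.

Let $Y$ be a set of standard basis vectors and let $x\in Y$. Let $e\in A$ add $x$ to every other vector of $Y$ and fix the remaining basis vectors. Then $Y\cap Ye=\{x\}$. So in any wreath product over $X$ with top group $A$, base elements $b,b'$ supported in $Y$ satisfy

$$[b,(b')^e]=x*[b|_x,b'|_x].\tag{3}$$

**Labels and colours.** We use 52 *labels*. Four are called $m_0,m_1,m_2,m_3$. The other 48, called *carriers*, form 16 triples

$$p_f=(p_{f1},p_{f2},p_{f3}),\qquad q_f=(q_{f1},q_{f2},q_{f3})\qquad(1\le f\le8).$$

Let $F$ now be the free product of $A$ and one further copy of $A$ for each label. Regard a label as the inclusion $A\to F$ of its copy. For $g\in A$, let $\alpha_g:A\to A\le F$ be the map $a\mapsto a^g$.

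Give each $\alpha_g$ *colour* 0, each $m_i$ colour 1, and $p_{fk},q_{fk}$ colour $k$. Let $F_i$ be generated by the images of the maps of colour $i$. Then $F=F_0*F_1*F_2*F_3$, with $F_0=A$.

**Blocks.** Split the basis into 64 ordered blocks of 16 vectors. Assign one block to each of the 16 triples and one to each of the 48 carriers. For a carrier $t$, let $\beta(t)$ be its own block and $\gamma(t)$ the block of its triple.

Let $u_t\in A$ swap $\beta(t)$ and $\gamma(t)$, preserving their order, and fix the other basis vectors. Let $v_t\in A$ fix $\gamma(t)$ pointwise and add the first vector of $\gamma(t)$ to every basis vector outside $\gamma(t)$. The pairs $(u_t,v_t)$ are conjugate under permutations of the blocks. Choose $u,v,g_t\in A$ with $(u^{g_t},v^{g_t})=(u_t,v_t)$ for all $t$.

**Lists.** Define eight lists of triples of coloured maps.

* For $k=1,2,3$, the list $\mathcal L_k$ consists of the 16 triples $(t,\,m_{c(t)},\,\alpha_{g_t})$, where $t$ is a carrier of colour $k$.
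* The list $\mathcal L_4$ consists of the four triples $(m_i,m_j,m_k)$ with $i<j<k$.
* For $i=0,1,2,3$, the list $\mathcal L_{5+i}$ consists of the single triple $(m_i,m_i,\alpha_1)$.

Here $c(q_{fk})=k$, and $c(p_{fk})$ is the common colour of the $k$-th entries in $\mathcal L_f$. This is not circular, since all the $m_i$ have colour 1. Put $\mathcal L_f^+=\mathcal L_f\cup\{p_f,q_f\}$.

**Recursion.** Define $\psi:F\to F\wr_XA$ as follows. It maps $A$ identically to the top group. For a label $t$, it maps $t(a)$ to the base element $(t|_x(a))_{x\in X}$, where each $t|_x$ is a coloured map or the trivial map. Sections of triples are taken entrywise.

* At the successive vectors of its block, $p_f$ has as sections the triples of $\mathcal L_f$.
* At the first two vectors of its block, $q_f$ has the sections $p_f$ and $q_f$.
* For each carrier $t$, the sections of $m_{c(t)}$ on $\beta(t)$ copy those of $t$ on $\gamma(t)$.

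All other sections are trivial. This recursion defines an action of $F$ on $X^*$. Let $N$ be its kernel and put $G=F/N$.

### 6.2. The group satisfies the hypotheses

Distinct labels of the same colour have disjoint supports. So the image $C_i$ of $F_i$ in $G$ is a finite direct power of $A$.

The non-trivial sections of a carrier $t$ have colour $c(t)$, and those of $m_i$ have colour $i$. Every label occurs in some $\mathcal L_f^+$, as does $\alpha_1$. Each of these maps is therefore a section of a carrier, and hence of the appropriate $m_i$. Since $A$ is perfect, (3) shows that the image of $\langle A,m_i(A)\rangle$ in $G$ is the finite group

$$W_i=C_i\wr_XA.$$

The $C_i$ generate $G$, so $G=G\wr_XA$. In particular, $G$ is infinite, self-similar, level-transitive and regular branch over itself.

For every carrier $t$ and all $a,b\in A$, we have in $G$

$$t([a,b])=\big[m_{c(t)}(a)^{u_t},\ m_{c(t)}(b)^{u_tv_t}\big].\tag{4}$$

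Indeed, the two elements on the right agree with $t(a)$ and $t(b)$ on $\gamma(t)$. Outside $\gamma(t)$, the first is supported on basis vectors and the second on non-basis vectors.

Regard a triple $\tau$ as a homomorphism from $P=A*A*A$ to $F$. For $\tau\in\mathcal L_f$, the image of $\tau(P)$ in $G$ is a direct power of $A$ if $f=4$. Otherwise it is one of the $W_i$, using (4) when $f\le3$. Put

$$R_f=\bigcap_{\tau\in\mathcal L_f}\tau^{-1}(N).$$

This is a normal subgroup of finite index in $P$, and

$$p_f^{-1}(N)=q_f^{-1}(N)=R_f.\tag{5}$$

For $p_f$ this holds by construction. The element $q_f(r)$ fixes the first level and has sections $p_f(r),q_f(r),1,\dots,1$. By induction on the level, it acts trivially exactly when $p_f(r)$ does.

Thus $\tau(P)$ has finite image in $G$ for every $\tau\in\mathcal L_f^+$. The recursion also shows:

$$\text{for each }x,\text{ the sections at }x\text{ of }F_1*F_2*F_3\text{ lie in a single }\tau(P),\ \ \tau\in\textstyle\bigcup_f\mathcal L_f^+.\tag{6}$$

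Hence the image of $F_1*F_2*F_3$ in $G$, which fixes the first level, is finite. Let $D$ be its order.

Generate $G$ by the images of all elements of the 53 free factors of $F$. Sections of generators are generators, and elements of $A$ have trivial sections. If $\|g\|>D$, a shortest word for $g$ contains a letter from $A$, so $\|g|_x\|<\|g\|$ for all $x$. Thus $G$ is contracting. Since sections never increase length, it is also contracting in the sense of [11].

### 6.3. The group is finitely presented

Let $M$ be the normal closure in $F$ of the subgroups $\tau(R_f)$, for $1\le f\le8$ and $\tau\in\mathcal L_f^+$. By (5), $M\le N$. Each $R_f$ has finite index in $P$ and so is finitely generated. Hence $\Gamma=F/M$ is finitely presented. Let $\pi:F\to\Gamma$ be the quotient map. We prove that $M=N$.

**Step 1. The following hold in $\Gamma$.**

* (α) The subgroup $\Gamma_i=\langle A,m_i(A)\rangle$ maps isomorphically onto $W_i$.
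* (β) The subgroups $m_i(A)$ and $m_j(A)$ commute for $i\ne j$.
* (γ) For every carrier $t$, we have $t(A)\le\Gamma_{c(t)}$.

Statement (α) holds because $\mathcal L_{5+i}$ has a single member, so all relations of that triple are imposed. Statement (β) holds because $R_4$ contains all commutators between distinct factors of $P$.

For (γ), use subscripts to indicate the factors of $P$. By (4), every member of $\mathcal L_1,\mathcal L_2,\mathcal L_3$ sends the element

$$[a,b]_1^{-1}\,\big[a_2^{\,u_3},\ b_2^{\,(uv)_3}\big]$$

into $N$. This element therefore lies in $R_1\cap R_2\cap R_3$. So (4) holds in $\Gamma$, and (γ) follows because $A$ is perfect.

**Step 2. There is a homomorphism $\theta:F\wr_XA\to\Gamma$ with $\theta\psi=\pi$.**

For $w\in F_i$, let $\lambda_x(w)\in\Gamma_i$ correspond under (α) to $x*w\in W_i$. These maps extend to homomorphisms $\lambda_x:F\to\Gamma$, with $\lambda_x(w)^a=\lambda_{xa}(w)$ for $a\in A$.

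We claim that $\lambda_x(A')$ and $\lambda_y(A'')$ commute whenever $x\ne y$ and $A'\le F_i$, $A''\le F_j$ are among the 53 free factors. If $i=j$, this follows from (α).

Suppose that $i\ne j$. Let $Y_i$ be the union of the blocks $\beta(t)$ with $c(t)=i$; it contains the support of $m_i$. Let $U_i\le A$ be the general linear group of the span of $Y_i$, fixing all other basis vectors. The sets $Y_i$ and $Y_j$ are disjoint. So in $\Gamma$ the subgroups

$$\langle U_i,m_i(A)\rangle\quad\text{and}\quad\langle U_j,m_j(A)\rangle$$

commute: use (β) for the pair $m_i(A),m_j(A)$, and (α) for the other three pairs.

Some section of $m_i$, at a vector $x\in Y_i$, has image $A'$. By (3) and (α), the first subgroup contains $\lambda_x(A')$. Likewise the second contains $\lambda_y(A'')$ for some $y\in Y_j$. This proves the claim for one pair $x\ne y$, and 2-transitivity gives it for all pairs.

The maps $\lambda_x$ and the natural map $A\to\Gamma$ therefore define a homomorphism $\theta$. By (γ), the maps $\pi$ and $\theta\psi$ send each of the 53 free factors into the same subgroup $\Gamma_i$. They agree after projection to $G$, so they agree by (α).

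**Step 3. We have $R_f=[R_f,P]$.**

Consider the class of finite groups whose composition factors are all isomorphic to $A$. It contains the $W_i$ and the direct powers of $A$. It is closed under finite subdirect products, since a subdirect product of $W$ and $W'$ maps onto $W$ with kernel a normal subgroup of $W'$. So it contains $P/R_f$.

By (F1), (F3) and induction, every group in this class is perfect and has $H_2=0$. The claim follows from the exact sequence

$$0=H_2(P/R_f)\to R_f/[R_f,P]\to H_1(P)=0.$$

**Step 4. If $w\in N$ and all $w|_x$ lie in $M$, then $w\in M$.**

Each $\tau\in\mathcal L_f^+$ is the section, at some $x$, of a triple $\sigma\in\{p_f,q_f\}$. Let $r\in R_f$. Since $\sigma(r)\in M$, Step 2 gives $\psi(\sigma(r))\in\ker\theta$. For every $z\in P$, the normal subgroup $\ker\theta$ then contains

$$[\psi(\sigma(r)),\ x*\tau(z)]=x*\tau([r,z]).$$

By Step 3, it contains $x*\tau(R_f)$. By normality and the transitivity of $A$, it contains $M^X$. For $w$ as stated we have $\psi(w)\in M^X$, so $\pi(w)=\theta\psi(w)=1$.

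**Step 5. We have $M=N$.**

First, $\tau(P)\cap N\le M$ for every $\tau\in\mathcal L_f^+$. There are three cases.

* For $\tau=p_f$ or $q_f$, this follows from (5).
* For $\tau\in\mathcal L_f$ with $f\ne4$, it follows from (α) and (γ).
* For $\tau\in\mathcal L_4$, use (β) to write an element modulo $M$ as $m_i(a)m_j(a')m_k(a'')$. The factors have disjoint supports. If the product lies in $N$, each factor lies in $N$, and hence in $M$ by (α).

Now induct on the syllable length of $w\in N$ in the free product of the 53 factors. If $w$ has a syllable in $A$, its sections are shorter elements of $N$, and so lie in $M$. If it has none, its sections lie in $M$ by (6) and the preceding paragraph. In both cases Step 4 gives $w\in M$.

Hence $G=\Gamma$, which proves Theorem B. ∎

## 7. The summand $B_0$ need not be finitely generated

**Proposition 3.** *There is a group $G$ satisfying the hypotheses of Theorem A such that $H_2(G)$ modulo torsion is $\mathbb Z[1/2]^k$ for some $k\ge1$.*

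If $B_0$ and $B$ are finitely generated, then $B_0\oplus B^\infty$ is free abelian modulo torsion. So Theorem A(2) cannot be strengthened in that way. In particular, the variant in [1, §3.2] with both groups finite also fails.

*Proof.* Let $I=\{z\in\mathbb Z^5:\sum z_i=0\}$ and $\Lambda=(I\oplus I)\rtimes\operatorname{Alt}(5)$. This group is perfect. It has $H_2(\Lambda;\mathbb Q)\ne0$, because $I\oplus I$ carries a non-zero invariant alternating form.

Write the affine action of $\Lambda$ on $I\oplus I\cong\mathbb Z^8$ in binary. This gives a faithful self-similar action on words in 256 digits. Taking a section halves the translation part up to a bounded error. The stabiliser of the digit 0 is $\Lambda_2=2(I\oplus I)\rtimes\operatorname{Alt}(5)$, and its section map is the halving isomorphism $\Lambda_2\to\Lambda$.

Let $A=\mathrm{GL}_{258}(\mathbb F_2)$ act on the set $X$ of non-zero vectors. Identify the basis with the digits and two further letters $x_1,x_2$. Let $\bar A$ be a copy of $A$ and put $\Gamma=A*(\bar A\times\Lambda)$. Define $\psi:\Gamma\to\Gamma\wr_XA$ as follows:

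* $A$ maps identically to the top group;
* $\bar a$ maps to $(x_1*a)(x_2*\bar a)$;
* $\Lambda$ maps by its recursion, using permutation matrices and trivial sections outside the digits.

By (3) and the perfectness of $A$ and $\Lambda$, the map $\psi$ is onto. So the image $G$ of $\Gamma$ in $\operatorname{Aut}(X^*)$ satisfies $G=G\wr_XA$.

An element of $\Gamma$ with at least two syllables has sections with fewer syllables. Hence all sufficiently deep sections of each element lie in a fixed finite subset of $A\cup\bar A\cup\Lambda$. Thus $G$ is contracting, after replacing $X$ by a power as in Section 2. Since these three groups act faithfully, $G$ is the direct limit of

$$\Gamma\to\Gamma\wr A\to(\Gamma\wr A)\wr A\to\cdots.$$

For a perfect group $\Delta$, inclusion of a coordinate induces a surjection $H_2(\Delta)\to H_2(\Delta\wr A)$, by Künneth, (F1) and (F3). By the double coset formula it has a left inverse $\rho$, namely transfer to a point stabiliser followed by the section map. It is therefore a natural isomorphism, and

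$$H_2(G)=\varinjlim\,\big(H_2(\Gamma),\ \rho\psi_*\big).$$

On $H_2(\Gamma;\mathbb Q)=H_2(\Lambda;\mathbb Q)$, the double coset formula identifies $\rho\psi_*$ with transfer to $\Lambda_2$ followed by halving. Transfer followed by inclusion is multiplication by 256, and doubling the lattice multiplies $H_2(\Lambda;\mathbb Q)$ by 4. So $\rho\psi_*$ is rationally multiplication by 64. Since $H_2(\Gamma)$ is finitely generated of positive rank, the result follows. ∎
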